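# Riemannian coverings with spectrum of measure zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed Riemannian manifold with large fundamental group has an infinite covering whose Laplace spectrum has Lebesgue measure zero. In every dimension at least two, some infinite covering of a closed hyperbolic manifold has purely singular continuous Cantor spectrum of measure zero. In particular, the spectrum of a noncompact manifold of bounded geometry need not contain a half-line, or any interval.

## 1. Introduction

Write $\sigma(X)$ for the $L^2$-spectrum of the Laplacian $\Delta\ge0$ of a complete manifold $X$, and $|\cdot|$ for Lebesgue measure. A *Cantor set* is a nonempty closed nowhere dense subset of $\mathbb R$ without isolated points. It may be unbounded.

### Previous results

Post [Po], Lledó–Post [LP] and Khrabustovskyi [Kh] constructed coverings of closed manifolds with an arbitrarily large finite number of spectral gaps. Schoen and Tran [ST] did this for every noncompact covering of every closed manifold. In these results the metric is chosen according to the number of gaps required.

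Schoen and Tran remark that it is much more difficult to obtain infinitely many gaps with bounded geometry. They also ask for a Riemannian analogue of the Bethe–Sommerfeld property, by which the spectrum of a smooth periodic Schrödinger operator on $\mathbb R^d$, $d\ge2$, contains a half-line [Pa].

Lott [L] obtained infinitely many gaps on a negatively curved surface of *finite* area. For infinite volume, Mari, Ranieri, Sampaio and Vitório list the following as open [MRSV, Question 1].

> If a complete manifold $X^d$ has $\mathrm{Ric}\ge-(d-1)$ and infinite volume, must $\sigma(X)$ contain a half-line?

Zero-measure spectrum is known for special discrete graphs [BG, KS] and for aperiodic metric graphs [DFS, BS]. Singular continuous spectrum is known for specially constructed Riemannian metrics [S2].

### New results

A group is *large* if a subgroup of finite index surjects onto a nonabelian free group.

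**Theorem 1.** *Let $M$ be a closed connected Riemannian manifold with large fundamental group. There are a tower of finite connected coverings $M\leftarrow M_0\leftarrow M_1\leftarrow\cdots$ and a connected infinite-sheeted covering $X\to M$ such that*
$$\sigma(X)=\sigma_{\rm ess}(X)=\overline{\textstyle\bigcup_j\sigma(M_j)},\qquad |\sigma(X)|=0 .$$
*Moreover, $\sigma(X)$ is the union of an unbounded Cantor set and an at most countable set.*

The metric on $M$ is arbitrary and is not changed. The theorem applies to all closed surfaces of negative Euler characteristic and, by Agol [A], to all closed hyperbolic 3-manifolds.

Since $X$ has bounded geometry and infinite volume, the answer to the question above is no. The essential spectrum has infinitely many gaps, and the Bethe–Sommerfeld property fails in the class of coverings considered in [ST]. In the language of Kollár and Sarnak [KS], the tower has a gap set of full measure.

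**Theorem 2.** *Let $P$ be a compact connected Riemannian manifold with at least three boundary components, whose double $M$ is a smooth Riemannian manifold. Then $M$ has a connected infinite covering whose spectrum is a Cantor set of measure zero and is purely singular continuous.*

One may take any hyperbolic pair of pants. In every dimension $d\ge3$ there are also compact hyperbolic manifolds with at least three boundary components, all totally geodesic [GL, Proposition 4.3]. So the examples can have **constant curvature $-1$ in every dimension $d\geq 2$**.

Our coverings are built aperiodically and have $0\in\sigma(X)$. We make no claim about normal coverings, or about manifolds with $\inf\sigma>0$.

### Method

We start from the idea of Damanik, Fang and Sukhtaiev [DFS]: geometry alone can produce a null spectrum, if highly symmetric cells are assembled aperiodically. In their graphs, symmetry confines everything except one radial channel to degenerate eigenspaces, and Kotani theory handles that channel.

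On a manifold, unique continuation forbids exact confinement. We prove a quantitative substitute. A large nonabelian symmetry group forces a cell to have few distinct eigenvalues. By Boole's equality, such a cell transmits almost nothing between typical ports, outside a small set of energies. We then repeat this on infinitely many scales.

Section 6 records a short, direct application of the one-dimensional mechanism, which confirms an expectation of Lott.

## 2. Blocks

A *pattern* is a bipartite graph whose edges are coloured $1,2,3$, with exactly one edge of each colour at each vertex. It may be finite or countable, may be disconnected, and may have multiple edges.

Let $P$ be a compact connected Riemannian manifold. Suppose its boundary components are divided into three nonempty groups, the *faces* $\partial_1P,\partial_2P,\partial_3P$. Let $\iota_i$ be an isometric involution of $\partial_iP$, possibly the identity.

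For a pattern $V$, form $P[V]$ as follows. Take one copy of $P$, a *tile*, for each vertex. For each edge of colour $i$, glue the two faces $\partial_iP$ by $\iota_i$. The glued faces form a *wall* of colour $i$. Let $DP$ be the result for the pattern with two vertices.

We call $P$ a *block* if $DP$ is a smooth Riemannian manifold, and a *mirror block* if in addition every $\iota_i$ is the identity. For a block, the bipartition of $V$ defines a Riemannian covering $P[V]\to DP$.

**Superblocks.** Let $F$ be a finite connected graph satisfying the definition of a pattern, except that some edges are free half-edges. Divide the free half-edges into three nonempty classes. Gluing along the full edges gives a manifold $P'=P[F]$. Let $\partial_jP'$ be the union of the free faces of class $j$, each carrying its old involution. For every pattern $V$,
$$P'[V]=P[F\times V]. \tag{1}$$
Here $F\times V$ has one copy of $F$ for each vertex of $V$. A free half-edge of class $j$ is joined to the same half-edge in the $j$-adjacent copy. This graph is bipartite, by the product of the two bipartition signs.

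Thus $P'$ is a block, which we call a *superblock* of $P$, and $DP'$ covers $DP$. A superblock of a superblock is a superblock. A superblock of a mirror block is a mirror block.

**Lemma 3.** *If $\pi_1M$ is large, there is a block $P$ such that $DP$ is a finite covering of $M$.*

*Proof.* Some finite covering $M'$ has a $\pi_1$-surjective map to a wedge of three circles. Make this map transverse to the midpoints of the circles. Their preimage is a closed two-sided hypersurface.

Each complementary component maps into a contractible set. So the surjection factors through the fundamental group of the dual graph, which therefore has rank at least three. Three edges outside a spanning tree give three disjoint two-sided hypersurfaces with connected complement.

Cut $M'$ along them to obtain $P$, and let $\iota_i$ exchange the two copies of the $i$-th hypersurface. Then $DP$ is a double covering of $M'$. ∎

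## 3. A block that is opaque at most energies

**Proposition 4.** *Let $P$ be a block and let $\Lambda,\varepsilon>0$. For every sufficiently large $n\equiv3\pmod 4$ there are a superblock $P'$ with $n!$ tiles, only six of which meet $\partial P'$, and a set $K\subset[0,\Lambda]$ with $|K|<\varepsilon$, such that*
$$\sigma(P'[V])\cap[0,\Lambda]\subset K\quad\text{for every pattern }V.$$

We need a standard vector-valued consequence of Boole's equality.

**Lemma 5.** *There is an absolute constant $C_0$ with the following property. For vectors $A_\lambda$ in a Hilbert space, indexed by finitely many real numbers $\lambda$, and for $s>0$,*
$$\Big|\Big\{E\in[0,\Lambda]:\Big\|\sum_\lambda\frac{A_\lambda}{\lambda-E}\Big\|>s\Big\}\Big|\le C_0\Big(\frac\Lambda s\sum_\lambda\|A_\lambda\|\Big)^{1/2}.$$

*Proof.* Let $f(E)=\sum c_\lambda/(\lambda-E)$ with $c_\lambda$ real, and put $c=\sum|c_\lambda|$. If all $c_\lambda\ge0$, Boole's equality states that $|\{|f|>s\}|=2c/s$. Splitting by sign gives $|\{|f|>s\}|\le4c/s$ in general. Hence
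$$\int_0^\Lambda|f|^{1/2}\,dE\le\int_0^\infty\min(\Lambda,4c/s^2)\,ds=4(c\Lambda)^{1/2}.$$
Take $c_\lambda=\operatorname{Re}\langle\gamma,A_\lambda\rangle$, where $\gamma$ is a standard Gaussian vector in the real span of the $A_\lambda$. Taking expectations and using Jensen's inequality gives
$$\int_0^\Lambda\Big\|\sum_\lambda \frac{A_\lambda}{\lambda-E}\Big\|^{1/2}dE\le C_0\Big(\Lambda\sum_\lambda\|A_\lambda\|\Big)^{1/2}.$$
Now apply Chebyshev's inequality. ∎

### Proof of Proposition 4

**Step 0: constants depending only on $P$ and $\Lambda$.** Put $\Theta=\operatorname{tr}e^{-\Delta_{DP}}$. Write $p^Z$ for the heat kernel of $Z$ at time $1$. For a finite covering $\pi:Z\to DP$,
$$\sum_{y\in\pi^{-1}(\pi x)}p^Z(x,y)=p^{DP}(\pi x,\pi x), \tag{2}$$
and all terms are nonnegative.

Fix $r>0$ so small that the closed $r$-neighbourhood of $\partial_1P$ is a normal collar disjoint from the other faces. In any $P[V]$, each wall of colour 1 then has a two-sided *collar* $U$ of radius $r$. These collars are disjoint, and each maps isometrically onto the one in $DP$.

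Fix smooth functions $\chi,\eta$ of the distance to the wall, with values in $[0,1]$, such that:

- $\chi=1$ up to distance $r/2$, and $\chi=0$ beyond $3r/4$;
- $\eta=1$ up to distance $r/8$, and $\eta=0$ beyond $r/4$.

Write $\|\cdot\|_U$ for the norm of $L^2(U)$. Caccioppoli's inequality gives $C_1=C_1(P,\Lambda)$ such that, for smooth $w$ and $E\in[0,\Lambda]$,
$$\|[\Delta,\xi]w\|\le C_1\big(\|w\|_U+\|(\Delta-E)w\|_U\big),\qquad \xi\in\{\chi,\eta\}. \tag{3}$$
The same inequality holds on any union of collars.

**Step 1: a cell with few distinct eigenvalues.** Consider the following permutations of $\mathbb Z/n$:
$$s_1:x\mapsto-x,\qquad s_2:x\mapsto1-x,\qquad s_3=(0\ 1).$$
They are odd involutions, since $n\equiv3\pmod4$, and they generate $S_n$. So the Cayley graph $\Gamma$, with edges $\{g,gs_i\}$ of colour $i$, is a connected pattern.

Let $Y=P[\Gamma]$. It is a normal covering of $DP$ with deck group $A_n$, of order $N=n!/2$. Its walls of colour 1 correspond to the edges $\{g,gs_1\}$ with $g\in A_n$. Call their collars $U_g$.

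Let $\Pi_\lambda$ be the eigenprojections of $\Delta_Y$, of rank $m_\lambda$. Let $n_\rho(\lambda)$ be the multiplicity in $\operatorname{ran}\Pi_\lambda$ of an irreducible representation $\rho$ of $A_n$, of dimension $d_\rho$. By orthogonality of characters and (2),
$$\sum_\lambda e^{-\lambda}n_\rho(\lambda)=\frac1N\sum_{g\in A_n}\overline{\operatorname{tr}\rho(g)}\int_Yp^Y(g^{-1}x,x)\,dx\le d_\rho\Theta .$$
The group $A_n$ has at most $2^n$ conjugacy classes, and $\sum d_\rho^2=N$. Hence $\sum d_\rho\le(2^nN)^{1/2}$.

For any $L>0$, the number of *distinct* eigenvalues of $Y$ in $[0,L]$ is therefore at most $e^L\Theta(2^nN)^{1/2}$. Their total multiplicity is at most $e^L\Theta N$. By Cauchy–Schwarz,
$$\frac1N\sum_{\lambda\le L}\sqrt{m_\lambda}\le\delta_n:=e^L\Theta\,(2^n/N)^{1/4}. \tag{4}$$
For fixed $L$, we have $\delta_n\to0$. We will fix $L$ in Step 3, independently of $n$.

**Step 2: three ports.** With Hilbert–Schmidt norms, put
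$$c(g,h)=\sum_{\lambda\le L}\|1_{U_g}\Pi_\lambda1_{U_h}\|_{\rm HS}.$$
The collars are disjoint, so $\sum_{g,h}\|1_{U_g}\Pi_\lambda1_{U_h}\|_{\rm HS}^2\le m_\lambda$. By Cauchy–Schwarz and (4), the mean of $c$ over $A_n\times A_n$ is at most $\delta_n$.

Choose $g_1,g_2,g_3\in A_n$ independently and uniformly. With probability at least $1/2$,
$$c(g_i,g_j)\le6\delta_n\quad\text{for all }i\ne j. \tag{5}$$
The edges of colours 1 and 2 form disjoint cycles of length $2n$. With probability at least $1-3n/N$, the three edges $e_j=\{g_j,g_js_1\}$ lie on different cycles. For large $n$, fix a choice with both properties.

Cut each $e_j$ into two free half-edges of class $j$. The resulting graph $F$ is connected, because the cut edges lie on disjoint cycles. Define $P'=P[F]$.

Given a pattern $V$, we compare the following manifolds, all made from the same tiles:

- $X_0=Y\times V$, a disjoint union of copies of $Y$;
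- $X=P'[V]$, obtained from $X_0$ by cutting and regluing all copies of the walls $e_1,e_2,e_3$;
- $X_j$, for $j=1,2,3$, in which only the copies of $e_j$ are cut and reglued.

We identify their $L^2$-spaces. Put $\mathcal U_j=U_{g_j}\times V$. In each of these manifolds it is a union of collars.

The manifold $X_j$ is a disjoint union of copies of one closed manifold $Z_j$, one copy for each edge of colour $j$ in $V$. This $Z_j$ is made from two cut copies of $Y$. It is a finite covering of $DP$ and does not depend on $V$. The set $\mathcal U_j$ meets each copy of $Z_j$ in a union $W_j$ of two collars.

**Step 3: resolvent bounds.** Let $R_j=(\Delta_{X_j}-E)^{-1}$ for $0\le j\le3$. We exclude the finitely many $E\in[0,\Lambda]$ that are eigenvalues of $Y$ or of some $Z_j$.

Let $\Pi^j_\lambda$ be the eigenprojections of $Z_j$. By positivity and (2),
$$\sum_{\lambda\le\Lambda+1}\|1_{W_j}\Pi^j_\lambda1_{W_j}\|_{\rm HS}\le e^{\Lambda+1}\int_{W_j}p^{Z_j}(x,x)\,dx\le2e^{\Lambda+1}\Theta .$$
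The eigenvalues above $\Lambda+1$ contribute an operator of norm at most $1$ to the resolvent. By Lemma 5 there is $a=a(P,\Lambda,\varepsilon)$, *independent of $n$, $L$ and the ports*, such that
$$\|1_{\mathcal U_j}R_j1_{\mathcal U_j}\|\le a\qquad(j=1,2,3) \tag{6}$$
outside a set of energies of measure less than $\varepsilon/2$.

Now define $t$ and $L$ by
$$2tC_1(1+aC_1)=\tfrac12,\qquad L=\Lambda+2/t .$$
The eigenvalues of $Y$ above $L$ contribute an operator of norm at most $t/2$ to $R_0$. Apply Lemma 5 and (5) to the remaining eigenvalues. This gives
$$\|1_{\mathcal U_j}R_01_{\mathcal U_i}\|\le t\qquad(i\ne j) \tag{7}$$
outside a set of measure at most $3C_0(12\Lambda\delta_n/t)^{1/2}$. For large $n$ this is less than $\varepsilon/2$.

Let $K$ be the union of the excluded sets. Then $|K|<\varepsilon$. The operators in (6) and (7) are direct sums of copies of operators on $Z_j$ and $Y$, so $K$ does not depend on $V$.

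**Step 4: gluing.** Fix $E\in[0,\Lambda]\setminus K$. Let $u\in C_c^\infty(X)$ and $f=(\Delta-E)u$. We prove $\|u\|\le C\|f\|$, where $C$ denotes constants independent of $u$. Since $\Delta$ is essentially self-adjoint on $C_c^\infty(X)$, this gives $E\notin\sigma(X)$.

Let $\chi_j,\eta_j$ be the cutoffs on $\mathcal U_j$. Put
$$q_j=-[\Delta,\chi_j]u,\qquad v=\Big(1-\sum_j\chi_j\Big)u,\qquad f_0=\Big(1-\sum_j\chi_j\Big)f .$$
These functions vanish near all reglued walls, so they are smooth on $X_0$. There $(\Delta-E)v=f_0+\sum_j q_j$. Hence, for each $j$,
$$v=R_0q_j+h_j,\qquad\text{where } h_j=R_0f_0+\sum_{i\ne j}R_0q_i .$$
By (3) and (7),
$$\|h_j\|_{\mathcal U_j}\le tC_1\sum_{i\ne j}\|u\|_{\mathcal U_i}+C\|f\|. \tag{8}$$

Define
$$w_j=\chi_ju+(1-\eta_j)R_0q_j .$$
This is smooth and compactly supported on $X_j$. Indeed, $X_j$ agrees with $X$ on $\mathcal U_j$, and with $X_0$ away from the copies of the wall $e_j$.

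Near $\operatorname{supp}\eta_j$ we have $q_j=0$ and $v=0$, so $R_0q_j=-h_j$ there. Consequently
$$(\Delta-E)w_j=(\chi_jf-q_j)+q_j-[\Delta,\eta_j]R_0q_j=\chi_jf+[\Delta,\eta_j]h_j .$$
The right side is supported in $\mathcal U_j$. Also $(\Delta-E)h_j=f_0$ on $\mathcal U_j$. So (3) and (6) give
$$\|w_j\|_{\mathcal U_j}\le aC_1\|h_j\|_{\mathcal U_j}+C\|f\| .$$
On $\mathcal U_j$ we have $u=\chi_ju+(1-\eta_j)v=w_j+(1-\eta_j)h_j$. Combining this with (8),
$$\max_j\|u\|_{\mathcal U_j}\le2tC_1(1+aC_1)\max_j\|u\|_{\mathcal U_j}+C\|f\| .$$
The coefficient on the right equals $1/2$, so $\|u\|_{\mathcal U_j}\le C\|f\|$. By (3), $\|q_j\|\le C\|f\|$, and hence $\|v\|\le C\|f\|$. Finally $u=v+\sum_j\chi_ju$, so $\|u\|\le C\|f\|$. ∎

## 4. Proof of Theorem 1

**Construction.** Let $P_0$ be the block of Lemma 3. Given $P_j$, choose any superblock $Q_j$ of $P_j$, and identify $P_j$ with one of its tiles. For Theorem 1 one can take $Q_j=P_j$. The extra freedom is used in Section 5.

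Apply Proposition 4 to $Q_j$ with $\Lambda=j+1$, $\varepsilon=2^{-j}$ and $n!\ge j+7$. Call the result $P_{j+1}$. Identify $Q_j$ with a tile of $P_{j+1}$ that does not meet $\partial P_{j+1}$. Set
$$X=\bigcup_jP_j,\qquad M_j=DP_j .$$
By (1), $M_{j+1}$ covers $M_j$.

For fixed $j$, the tilings of $P_{j+1}\subset P_{j+2}\subset\cdots$ by copies of $P_j$ are compatible, and every free face is eventually glued. So $X=P_j[V_j]$ for an infinite connected pattern $V_j$. In particular, $X$ covers every $M_j$.

**Measure zero.** Since $X=P_{j+1}[V_{j+1}]$, Proposition 4 gives $|\sigma(X)\cap[0,j+1]|<2^{-j}$ for every $j$. Thus $|\sigma(X)|=0$.

**Identification of the spectrum.** A compactly supported approximate eigenfunction on $X$ is supported in the interior of some $P_j$, and so can be transplanted to $M_j$. Therefore $\sigma(X)\subset\overline{\bigcup_j\sigma(M_j)}$.

Conversely, lift an eigenfunction of $M_j$, with eigenvalue $\lambda$, to a bounded function $\varphi$ on $X$. By unique continuation, its $L^2$-norms on the $P_j$-tiles are bounded below.

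For $k\ge j$, the proportion of $P_j$-tiles of $P_{k+1}$ that meet $\partial P_{k+1}$ is at most $6/(k+7)$. Cut $\varphi$ off inside those tiles, using fixed cutoffs near their free faces, and normalize. This gives unit vectors $\varphi_k\in C_c^\infty(X)$ with $\|(\Delta-\lambda)\varphi_k\|\to0$ and $\|\varphi_k\|_\infty\to0$. They converge weakly to zero, so $\lambda\in\sigma_{\rm ess}(X)$.

**The Cantor part.** By the Cantor–Bendixson theorem, $\sigma(X)$ is the union of a perfect set and an at most countable set. The perfect set is null, hence nowhere dense. The next lemma shows that it is unbounded, and completes the proof.

**Lemma 6.** *If $X$ is a connected noncompact covering of a closed manifold, then $\sigma(X)\cap(r_0,\infty)$ is uncountable for every $r_0>0$.*

*Proof.* Fix $o\in X$ and points $y_k$ at distance $k+2$ from $o$. Let $f$ and $f_k$ be the $L^2$-normalized indicators of the unit balls at $o$ and $y_k$. On the connected open set $\mathbb C\setminus\sigma(X)$, consider the subharmonic functions
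$$\psi_k(z)=\frac1k\log\big|\langle(\Delta-z)^{-1}f,f_k\rangle\big|\le\frac1k\log\frac1{\operatorname{dist}(z,\sigma(X))}.$$

The function $h=(\Delta+1)^{-1}f$ is positive and solves $(\Delta+1)h=0$ away from $\operatorname{supp}f$. Harnack's inequality holds uniformly on $X$. Iterating it along a minimizing geodesic to $y_k$ gives $\psi_k(-1)\ge-C$.

For $\operatorname{Re}z=-s<0$, the Davies–Gaffney bound $\langle e^{-t\Delta}f,f_k\rangle\le e^{-k^2/4t}$ gives
$$|\langle(\Delta-z)^{-1}f,f_k\rangle|\le\int_0^\infty e^{-st-k^2/4t}\,dt\le\frac2s\,e^{-k\sqrt{s/2}} .$$

By the compactness theorem for subharmonic functions [H, Theorem 4.1.9], a subsequence of $(\psi_k)$ converges in $L^1_{\rm loc}$ to a subharmonic function $\psi\not\equiv-\infty$. It satisfies $\psi\le0$, and $\psi(z)\le-\sqrt{|\operatorname{Re}z|/2}$ in the left half-plane.

Suppose $\sigma(X)\cap(r_0,\infty)$ is countable. Closed polar sets are removable for subharmonic functions that are bounded above [R, Theorem 3.6.1]. So $\psi$ extends subharmonically to $\{|z|>r_0\}$. Its mean over $|z|=R$ is finite and convex in $\log R$, and is thus at least $-C\log R$ for large $R$. But the two upper bounds make this mean at most $-c\sqrt R$ with $c>0$. This is a contradiction. ∎

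## 5. Proof of Theorem 2

Let $\mathcal L$ be the pattern on $\mathbb Z$ in which $2k$ is joined to $2k+1$ by an edge of colour 1, and to $2k-1$ by edges of colours 2 and 3. The next lemma adapts Friedlander's argument for periodic operators with a reflection symmetry [F].

**Lemma 7.** *If $P$ is a mirror block, the Laplacian of $P[\mathcal L]$ has no eigenvalues.*

*Proof.* Put $\partial'=\partial_1P$ and $\partial''=\partial_2P\cup\partial_3P$. Floquet theory writes the Laplacian as a direct integral of operators $\Delta_\phi$ on $L^2(P)^2$, $0<\phi<\pi$. Here $\Delta_\phi$ is defined by the Dirichlet integral on
$$\mathcal D_\phi=\{(\alpha,\beta)\in H^1(P)^2:\ \alpha=\beta\text{ on }\partial',\ \ \alpha=e^{2i\phi}\beta\text{ on }\partial''\}.$$
It suffices to show that a fixed real $\lambda$ is an eigenvalue of $\Delta_\phi$ for only countably many $\phi$.

The substitution $\alpha=a+e^{i\phi}b$, $\beta=a+e^{-i\phi}b$ identifies $\mathcal D_\phi$ with the fixed space
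$$\mathcal H=\{(a,b)\in H^1(P)^2:\ a|_{\partial''}=0,\ b|_{\partial'}=0\}.$$
Let $q(u,v)=\int_P(\nabla u\cdot\nabla\bar v-\lambda u\bar v)$. Define bounded self-adjoint operators $\mathcal A$ and $\mathcal B$ on $\mathcal H$ by the respective forms
$$q(a,a')+q(b,b')\qquad\text{and}\qquad q(a,b')+q(b,a').$$
The form of $\Delta_\phi-\lambda$ becomes that of $2(\mathcal A+\zeta\mathcal B)$, where $\zeta=\cos\phi$.

*The operator $\mathcal B$ is injective.* Suppose $\mathcal B(a,b)=0$. Then $q(a,b')=0$ for every $b'$ vanishing on $\partial'$. Attach a second copy of $P$ along $\partial''$ and extend $a$ by zero. The extension is a weak solution of $\Delta a=\lambda a$ in the interior, and it vanishes on an open set. By unique continuation, $a=0$. The same argument across $\partial'$ gives $b=0$.

For each $\zeta\in(-1,1)$ with $\ker(\mathcal A+\zeta\mathcal B)\neq0$, choose a nonzero vector $x_\zeta$ in this kernel. Self-adjointness gives $\langle\mathcal Ax_\zeta,x_{\zeta'}\rangle=0$ for $\zeta\ne\zeta'$.

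The $x_\zeta$ are linearly independent. Indeed, applying $\mathcal A$ to a relation $\sum c_\zeta x_\zeta=0$ and using injectivity of $\mathcal B$ gives $\sum\zeta c_\zeta x_\zeta=0$. Any nontrivial relation could therefore be shortened.

The $x_\zeta$ with $\langle\mathcal Ax_\zeta,x_\zeta\rangle\le0$ span a subspace on which $\mathcal A\le0$. Since $\mathcal A$ is the identity plus a compact operator, there are only finitely many of them.

Normalize the others by $\langle\mathcal Ax_\zeta,x_\zeta\rangle=1$. Distinct ones satisfy $\|x_\zeta-x_{\zeta'}\|^2\ge2/\|\mathcal A\|$. As $\mathcal H$ is separable, there are only countably many. ∎

We now exclude eigenvalues of $X$ by a semicontinuity argument, in the spirit of Simon's Wonderland theorem [S1].

For a complete manifold $Z$ and $f\in L^2(Z)$, let $\nu$ be the even finite measure on $\mathbb R$ with Fourier transform $\hat\nu(t)=\langle\cos(t\sqrt{\Delta_Z})f,f\rangle$. Put
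$$I_T^Z(f)=\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)|\hat\nu(t)|^2dt=\iint\Big(\frac{\sin (T(x-y)/2)}{T(x-y)/2}\Big)^2d\nu(x)\,d\nu(y).$$
This is at least $\sum_x\nu(\{x\})^2$, and converges to that sum as $T\to\infty$. The sum vanishes exactly when $f$ lies in the continuous subspace of $\Delta_Z$.

Divide the boundary components of $P$ into three faces, making it a mirror block $P_0$ with $DP_0=M$. Run the construction of Section 4. All the $P_j$ are then mirror blocks.

When $P_k$ has been built, fix a dense sequence in $L^2(P_k)$. Let $\mathcal F_j\subset L^2(P_j)$ consist of the first $j$ terms of each of the sequences with $k\le j$. Choose $Q_j$ as follows.

Identify $P_j$ with tile $0$ of the chain $P_j[\mathcal L]$. By Lemma 7 there is $T_j$ such that
$$I_{T_j}^{P_j[\mathcal L]}(f)<2^{-j}\qquad\text{for all }f\in\mathcal F_j .$$
Let $Q_j$ be the union of the tiles $-\ell,\dots,\ell$, with $\ell$ even and so large that $\operatorname{dist}(P_j,\partial Q_j)>T_j$. It has exactly three free faces, so it is a superblock of $P_j$.

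Both $X$ and $P_j[\mathcal L]$ contain $Q_j$. By finite propagation speed for the wave equation,
$$I^X_{T_j}(f)=I_{T_j}^{P_j[\mathcal L]}(f)<2^{-j}\qquad\text{for all } f\in\mathcal F_j.$$
The sets $\mathcal F_j$ increase, and their union is dense in $L^2(X)$. So the continuous subspace is all of $L^2(X)$, and $\Delta_X$ has no eigenvalues.

An isolated point of the spectrum would be an eigenvalue. Hence the null set $\sigma(X)$ is a Cantor set. A null set carries no absolutely continuous measure, so the spectrum is purely singular continuous. ∎

## 6. A complement in finite volume

In the remark following the proof of [L, Theorem 3], Lott suggests that his construction should have variants with Cantor essential spectrum. Here symmetry leaves a single channel, exactly as in [DFS], and known one-dimensional results suffice.

**Proposition 8.** *For every $\varepsilon>0$ there is a complete surface of finite area, with curvature in $[-1-\varepsilon,-1+\varepsilon]$, whose essential spectrum is a Cantor set of measure zero.*

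*Proof.* We use the following consequence of Kotani theory and Boshernitzan's condition ([DFG]; see also [LSS]). Let $\omega\in\{0,1\}^{\mathbb Z}$ belong to the Fibonacci subshift, and let $v_0\ne v_1$ be smooth real functions on $[0,1]$. Put $W(t)=v_{\omega_k}(t-k)$ on $[k,k+1)$. Then the spectrum $\Sigma$ of $-d^2/dt^2+W$ on $\mathbb R$ is a Cantor set of measure zero.

Take a finite-area hyperbolic surface with one cusp $dt^2+e^{-2t}d\theta^2$, $t\ge0$. Fix a nonzero real $\beta\in C_c^\infty(0,1)$. Replace the cusp metric by $dt^2+f^2d\theta^2$, where
$$f=e^{-t+\delta p(t)},\qquad p(t)=\sum_{k\ge0}\omega_k\beta(t-k).$$
The area is finite. The curvature $-(1-\delta p')^2-\delta p''$ lies in the required interval for small $\delta>0$.

The essential spectrum is that of the cusp with a Dirichlet condition at $t=0$. On functions with mean zero on each circle, the Dirichlet integral dominates $c\int f^{-2}|u|^2$. As $f\to0$, this part has compact resolvent.

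On rotation-invariant functions the operator is $u\mapsto-f^{-1}(fu')'$. It is unitarily equivalent to $-d^2/dt^2+W$ on the half-line, with
$$W=\tfrac14(1-\delta p')^2+\tfrac\delta2p'' .$$
This has the form above, with $v_0=\frac14$ and $\int_0^1v_1=\frac14+\frac{\delta^2}4\int_0^1\beta'^2>\frac14$.

The essential spectrum on the half-line is contained in $\Sigma$, by Dirichlet decoupling. It contains $\Sigma$ because every finite word of $\omega$ recurs infinitely often to the right. ∎

## References

[A] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[BG] L. Bartholdi, R. Grigorchuk, *On the spectrum of Hecke type operators related to some fractal groups*, Proc. Steklov Inst. Math. 231 (2000).

[BS] R. Band, G. Sofer, *Zero measure Cantor spectrum for aperiodic metric tiling graphs*, arXiv:2610.02650.

[DFG] D. Damanik, J. Fillman, A. Gorodetski, *Continuum Schrödinger operators associated with aperiodic subshifts*, Ann. Henri Poincaré 15 (2014).

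[DFS] D. Damanik, L. Fang, S. Sukhtaiev, *Zero measure and singular continuous spectra for quantum graphs*, Ann. Henri Poincaré 21 (2020).

[F] L. Friedlander, *On the spectrum of a class of second order periodic elliptic differential operators*, Comm. Math. Phys. 229 (2002).

[GL] T. Gelander, A. Levit, *Counting commensurability classes of hyperbolic manifolds*, Geom. Funct. Anal. 24 (2014); arXiv:1401.8003.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[Kh] A. Khrabustovskyi, *Periodic Riemannian manifold with preassigned gaps in spectrum of Laplace–Beltrami operator*, arXiv:1105.2431.

[KS] A. Kollár, P. Sarnak, *Gap sets for the spectra of cubic graphs*, Comm. Amer. Math. Soc. 1 (2021).

[L] J. Lott, *On the spectrum of a finite-volume negatively-curved manifold*, Amer. J. Math. 123 (2001); arXiv:math/9908136.

[LP] F. Lledó, O. Post, *Existence of spectral gaps, covering manifolds and residually finite groups*, arXiv:math-ph/0503005.

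[LSS] D. Lenz, C. Seifert, P. Stollmann, *Zero measure Cantor spectra for continuum one-dimensional quasicrystals*, J. Differential Equations 256 (2014).

[MRSV] L. Mari, M. Ranieri, E. Sampaio, F. Vitório, *Spectral rigidity of manifolds with Ricci bounded below and maximal bottom spectrum*, arXiv:2506.19020.

[Pa] L. Parnovski, *Bethe–Sommerfeld conjecture*, Ann. Henri Poincaré 9 (2008).

[Po] O. Post, *Periodic manifolds with spectral gaps*, J. Differential Equations 187 (2003).

[R] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[S1] B. Simon, *Operators with singular continuous spectrum, I. General operators*, Ann. of Math. 141 (1995).

[S2] B. Simon, *Operators with singular continuous spectrum, VI. Graph Laplacians and Laplace–Beltrami operators*, Proc. Amer. Math. Soc. 124 (1996).

[ST] R. Schoen, H. Tran, *Complete manifolds with bounded curvature and spectral gaps*, J. Differential Equations 261 (2016); arXiv:1510.05046.
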